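# The Round Complexity of Leader Election and Coin Flipping with a Slim Honest Majority

Claude

*Autonomous unpublished manuscript*

**Abstract.** To elect a leader or flip a coin over a broadcast channel, without cryptography, $n$ players need an honest majority. We determine how many rounds they need when this majority is slim, with no restriction on the length of their messages. If a fraction $(1+\delta)/2$ of the players is honest, a success probability polynomial in $\delta$ requires $\Omega(\log(1/\delta))$ rounds, and this is tight up to an additive term $\log^* n$. For a majority of a single player, the answer is therefore $\Theta(\log n)$. In that case, we also show that the best success probability in a fixed number $r$ of rounds is $\exp(-n^{1/(r\pm O(1))})$. Both lower bounds come from a simulation of protocols by random Boolean formulas, with one layer of gates per round. Finally, no protocol succeeds with probability above $4\delta$, whatever its number of rounds. This improves Feige's bound $O(\delta^{1-\varepsilon})$.

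## 1. Introduction

In the full-information model of Ben-Or and Linial [1], a group of players makes a joint random choice by broadcasting messages in rounds. Some of the players cheat. They collude, have unlimited computing power, and see the honest messages of each round before sending their own. In *leader election*, the group chooses a player, who should be honest with reasonable probability. In *coin flipping*, it chooses a bit, and both values should keep a reasonable probability. Neither task is possible without an honest majority [15].

Suppose then that a fraction $(1+\delta)/2$ of the $n$ players is honest. For every fixed $\delta>0$, a constant success probability can be achieved [2], even in $\log^* n+O(1)$ rounds [6, 14]. The constants depend on $\delta$. Feige [6] gave a protocol with success probability $\Omega(\delta^{1.65})$, and showed that every protocol has success probability $O(\delta^{1-\varepsilon})$, for each $\varepsilon>0$. See [4] for a survey.

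How many rounds are necessary is a long-standing question. Russell, Saks and Zuckerman [13] proved a bound of order $\log^* n$ for one-bit messages. Filmus et al. [7] extended it to biased bits, and Chattopadhyay et al. [3] sharpened it to $\log^* n-O(1)$, for messages of up to $(\log^{(t)}n)^{0.99}$ bits in round $t$. For unrestricted messages, we know of no earlier superconstant lower bound, even for a majority of a single player.

We settle this question for slim majorities. A success probability polynomial in $\delta$ takes $\Theta(\log(1/\delta))$ rounds whenever $\log(1/\delta)\geq\log^* n$. We also describe how the success probability deteriorates with fewer rounds. Two questions remain open: the number of rounds for fixed $\delta$, and the exact exponent of $\delta$ when the number of rounds is unlimited.

After introducing the model in Section 2, we remove the $\varepsilon$ from Feige's bound in Section 3. Section 4 contains the main construction, which turns an $r$-round protocol into a random formula of depth $r+2$. The difficulty is that a formula does not know which players are honest, and hence over which messages it should average. We fix the side of most players, sample the messages of the others in advance, and allow a few samples to be overruled, at the price of a query to the input.

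Sections 5 and 6 show, for two choices of parameters, that this formula is likely to compute the majority function. Our lower bounds then follow from a theorem of Rossman [12]. Section 7 gives matching protocols, which follow Feige's approach, and collects our results in Theorem 12. Its consequences for round complexity are drawn in Section 8.

## 2. Protocols and Their Lower Probabilities

There are $n$ players, $h>n/2$ of whom are honest. We let
$$g:=2h-n,\qquad \delta:=g/n,\qquad \lambda:=1/\delta .$$
Messages belong to an arbitrary finite set $\Sigma$. A *situation* $s$ is a sequence of at most $r$ vectors in $\Sigma^n$. It is *final* if it has length $r$, and the empty situation is denoted by $\Box$.

An *$r$-round protocol* specifies a distribution $\pi_i(\cdot\,|s)$ on $\Sigma$ for each player $i$ and each non-final $s$, and an outcome $o(s)$ for each final $s$. In situation $s$, the honest players draw their messages independently from these distributions, after which the others choose theirs. Using fresh randomness is no restriction, since a player can resample her earlier coins conditionally on her earlier messages. In the *honest execution*, all $n$ players follow the protocol.

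Consider a coin-flipping protocol, a set $G$ of honest players and a bit $v$. The *lower probability* $V(s)=V_{G,v}(s)$ is the smallest probability of outcome $v$ that the other players can bring about, starting from $s$. For final $s$, it is the indicator of $o(s)=v$. For all other $s$,
$$V(s)=\mathbb E\,U(s,w_G),\qquad\text{where}\quad U(s,w_G):=\min_{w_{G^c}}V(sw) \tag{1}$$
and $w_G$ is the vector of honest messages. If $\sigma$ assigns messages to some players in $G$, then $V(s,\sigma)$ denotes the expectation in (1) with those messages fixed.

The *success probability* of a coin-flipping protocol is the minimum of $V_{G,v}(\Box)$ over both bits $v$ and all sets $G$ of size $h$. For leader election, it is the smallest probability that the outcome belongs to $G$, over all such $G$ and all strategies of the other players. A leader can flip a coin in one extra round, which costs a factor $2$ in success probability, so it suffices to prove lower bounds for coin flipping.

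Until the end of Section 6, we fix an $r$-round coin-flipping protocol with success probability $p>0$, and we let
$$k:=\ln(1/p).$$

Our first lemma is a simple instance of the correspondence between backward recursion and hedging by martingales [16, 17].

**Lemma 1.** *For every $G$ of size $h$ and every bit $v$, there is a martingale $M$ for the honest execution that starts at $p$, satisfies $0\leq M\leq V_{G,v}$, and is such that $M(sw)$ depends only on $s$ and $w_G$.*

*Proof.* Let $M(\Box):=p$ and $M(sw):=M(s)U(s,w_G)/V(s)$, where the quotient is read as zero if $V(s)=0$. All claims follow from (1) by induction. ∎

Our second lemma says that a small random group of players has little effect on a given function. Let $\varphi(x):=x\ln x-x+1$. This function is convex and non-negative, and $\varphi(x)\geq(1-x)^2/2$ on $[0,1]$.

**Lemma 2.** *Let $f$ be a $[0,1]$-valued function of independent variables $(w_i)_{i\in I}$, with mean $\mu>0$. Let $D$ be an independent, uniformly random subset of size $a\geq1$ of a set $R\subseteq I$, and let $f_D:=\mathbb E(f\,|\,w_D)$. Then*
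$$\mathbb E_D\operatorname{Var}(f_D)\leq\frac{a}{|R|}\operatorname{Var}(f)\qquad\text{and}\qquad \mathbb E\,\varphi(f_D/\mu)\leq\frac{2a}{|R|}\ln\frac1\mu .$$

*Proof.* In the orthogonal decomposition $f=\sum_{S\subseteq I}f^S$ of Efron and Stein [5], the variance of $f_D$ is the sum of $\mathbb E(f^S)^2$ over all non-empty $S\subseteq D$. Any non-empty $S$ is contained in $D$ with probability at most $a/|R|$. This gives the first inequality.

The distribution with density $f/\mu$ has relative entropy at most $\ln(1/\mu)$ with respect to the product distribution. For fixed $D$, its marginal on $D$ has relative entropy $\mathbb E\,\varphi(f_D/\mu)$. Relative entropy with respect to a product distribution is superadditive over disjoint sets of coordinates. Applying this to $\lfloor|R|/a\rfloor\geq|R|/(2a)$ random disjoint subsets of size $a$ gives the second inequality. ∎

## 3. A Bound for Any Number of Rounds

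Two majorities that aim at opposite outcomes cannot both succeed, so their martingales must be negatively correlated. This correlation can only come from the players they share. We average over pairs that share as few players as possible, much as in Khrapchenko's method for formula size [9].

**Proposition 3.** *We have $p\leq 2\delta/(1+3\delta)$. In particular, $k\geq\ln(\lambda/2)$.*

*Proof.* Let $G$ and $H$ be sets of size $h$ that together contain all players, so that $D:=G\cap H$ has size $g$. Let $M$ and $M'$ be the martingales of Lemma 1 for $(G,1)$ and $(H,0)$, and let $Y_t$ and $Y'_t$ be their increments in round $t$. Since $MM'=0$ in every final situation,
$$p^2=-\sum_{t=1}^r\mathbb E(Y_tY'_t).$$

Given the situation $s$ before round $t$ and the messages $w_D$ in that round, $Y_t$ and $Y'_t$ are independent. Therefore
$$p^2\leq\frac12\sum_{t=1}^r\mathbb E\Big(\mathbb E(Y_t\,|\,s,w_D)^2+\mathbb E(Y'_t\,|\,s,w_D)^2\Big).$$

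Now choose the pair $(G,H)$ uniformly at random. Given $G$, the martingale $M$ is fixed and $D$ is a uniformly random subset of $G$ of size $g$. The same is true for $H$ and $M'$. Moreover, $\sum_t\mathbb E Y_t^2\leq p(1-p)$ because $M$ takes values in $[0,1]$, and likewise for $M'$. The first inequality of Lemma 2 thus yields $p^2\leq(g/h)\,p(1-p)$. Hence $p\leq g/(h+g)=2\delta/(1+3\delta)$. ∎

## 4. From Protocols to Formulas

A *formula* is a tree of AND and OR gates of unbounded fan-in, with possibly negated variables at its leaves. Its *size* is its number of gates. Its *average sensitivity* is the expected number of coordinates of a uniformly random input whose flipping changes the output. We use the following result.

**Theorem 4** (Rossman [12, Theorem 4 and its proof]). *There is a constant $C_0$ such that, for all $\kappa\geq1$, every formula of depth at most $\kappa+1$ and size at most $S$ has average sensitivity at most $\big(C_0(1+\kappa^{-1}\ln S)\big)^{\kappa}$.*

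Our formula will describe a game between Alice, who wants outcome $1$, and Bob, who wants outcome $0$. They choose messages from lists of samples, a device that has also been used to shorten the messages of selection protocols [8].

Fix an odd number $m\leq\lambda/4$. Partition the players uniformly at random into $m$ *blocks* $D_1,\dots,D_m$ of size $g$, and two sets $A$ and $B$ of size $h-(m+1)g/2$. An input $z\in\{0,1\}^m$ gives Alice the set $A$ and the blocks with $z_j=1$, and gives Bob the rest. If $z$ has weight $(m+1)/2$, Alice has exactly $h$ players. If it has weight $(m-1)/2$, Bob has.

A *move* is a pair $(J,\ell)$, where $J\subseteq\{1,\dots,m\}$ indexes the blocks that are *claimed* and $\ell$ is a positive integer. We will specify a finite set of $N$ sequences of $r$ moves. These sequences and their prefixes are called *legal*. A legal sequence of length less than $r$ will always remain legal when $(\emptyset,1)$ is appended. A *position* is a pair of legal sequences of equal length, one for Alice and one for Bob. There are at most $N^2$ positions of each length.

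We recursively attach a random situation $s_u$ to each position $u$, starting with $\Box$ for the empty position. At each position $u$ of length less than $r$, draw fresh independent vectors $w^{u,\ell}$, one for each $\ell\in\mathbb Z$, from $\prod_i\pi_i(\cdot\,|s_u)$. If Alice next plays $(J,\ell)$ and Bob plays $(J',\ell')$, the new situation is $s_uw$, where:

- $w_i:=w_i^{u,\ell}$ if $i$ is in $A$, or in a block that Alice has claimed now or earlier;
- otherwise, $w_i:=w_i^{u,-\ell'}$ if $i$ is in $B$, or in a block that Bob has claimed now or earlier;
- otherwise, $w_i:=w_i^{u,0}$, which we call the *default* message.

None of this depends on $z$. For a position $u$ of length $r$, let
$$\Phi_u(z):=\Big(\bigwedge_{j\text{ claimed by Alice}}z_j\Big)\wedge\Big(o(s_u)\vee\bigvee_{j\text{ claimed by Bob}}z_j\Big).$$
With $\alpha_t$ and $\beta_t$ ranging over the legal moves of Alice and Bob in round $t$, our random formula is
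$$F(z):=\bigvee_{\alpha_1}\ \bigwedge_{\beta_1,\beta_2}\ \bigvee_{\alpha_2,\alpha_3}\ \bigwedge_{\beta_3,\beta_4}\cdots\ \Phi_{(\alpha,\beta)}(z).$$

**Lemma 5.** *The function $F$ is monotone, and it has a formula of depth at most $r+2$ and size at most $(r+m+2)N^2$.*

*Proof.* No negations occur. The moves account for $r+1$ layers of at most $N^2$ gates each. Every $\Phi_u$ has both a conjunctive and a disjunctive normal form with at most $m+1$ clauses. Choose the one whose top gate merges with the last of these layers. ∎

The next lemma is what will allow us to take union bounds over positions.

**Lemma 6.** *For a fixed position $u$, the situation $s_u$ is distributed as in the honest execution, and it is independent of the partition. Given $s_u$ and the partition, the unused default messages at the proper prefixes $u'$ of $u$ are independent, with distributions $\pi_i(\cdot\,|s_{u'})$.*

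*Proof.* Condition on the partition. Since $u$ is fixed, so is the vector from which each message is taken. In every round, the used and unused coordinates are therefore independent samples from the prescribed distributions. Later rounds depend only on the used ones. ∎

We call a claim of block $j$ *true* if Alice makes it and $z_j=1$, or if Bob makes it and $z_j=0$. A sequence or position is *truthful* if all its claims are true.

**Lemma 7.** *Let $z$ have weight $(m+1)/2$, and let $G$ be Alice's set of players. Suppose that Alice can choose legal moves with true claims, as a function of the current position, in such a way that every truthful sequence of Bob leads to a final position $u$ with $V_{G,1}(s_u)>0$. Then $F(z)=1$. The corresponding condition for Bob, with weight $(m-1)/2$ and outcome $0$, implies $F(z)=0$.*

*Proof.* If Bob is truthful, then $\Phi_u(z)=o(s_u)=1$. If he makes a false claim, Alice plays $(\emptyset,1)$ in all later rounds, and again $\Phi_u(z)=1$. The argument for Bob is the same, because a false claim by Alice makes $\Phi_u(z)=0$. ∎

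The moves in Lemma 7 may depend on the partition and on all the samples. At truthful positions the construction is symmetric, so we only need to describe strategies for Alice.

In the next two sections, we therefore fix $z$ of weight $(m+1)/2$, let $G$ be Alice's set of players, and write $V$ for $V_{G,1}$. A block is *open* if $z_j=1$ and Alice has not yet claimed it. In each round, she starts from the empty assignment $\sigma$ and inspects the open blocks in increasing order. She either *accepts* a block, by adding its default messages to $\sigma$, or claims it.

Her choice of $\ell$ then supplies the remaining messages of $G$. We write $U_\ell$ for the resulting value of $U(s_u,\cdot)$. Given everything that she has inspected, the $U_\ell$ are independent and identically distributed, with mean $V(s_u,\sigma)$. By (1), the next situation has lower probability at least $U_\ell$, whichever truthful move Bob makes.

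We will always apply Lemma 2 to a set $R$ that is obtained from $G$ by removing blocks. Such a set satisfies
$$|R|\geq h-mg\geq n/4. \tag{2}$$

## 5. Protocols with Few Rounds

When $r$ is small, we can let the number of permitted claims grow quickly from one round to the next. This allows $m$ to be large, and gives a sharp exponent.

**Proposition 8.** *There is a constant $C$ such that, whenever $\delta\leq1/2$,*
$$k\geq\frac{\lambda^{1/(r+4)}}{(C\ln\lambda)^{r+1}} .$$

*Proof.* Let $d_t:=\lceil k\rceil\,\lceil20\ln\lambda\rceil^t$ for all $t\geq0$. Since $k\geq\ln2$, it suffices to show that
$$\lambda\leq(C_1d_{r+1})^{r+4} \tag{3}$$
for some constant $C_1$. We may assume that $\lambda\geq200d_r$. Let $m$ be the largest odd number not exceeding $\lambda/(200d_r)$, so that $m\geq\lambda/(600d_r)$.

A move $(J,\ell)$ is legal in round $t$ if $|J|\leq d_t$ and $\ell\leq e^{2d_t}$. There are at most $((m+1)e^2)^{d_t}\leq\lambda^{d_t}$ such moves. The number of positions of length $t$ is therefore at most
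$$\lambda^{4d_t}\leq e^{d_{t+1}/5}. \tag{4}$$

Alice tries to keep $V\geq e^{-d_t}$ after $t$ rounds. This holds for $t=0$. Fix a truthful position $u$ of length $t-1$, condition on $G$ and on $s=s_u$, and suppose that $V(s)\geq e^{-d_{t-1}}$. By Lemma 6, the open blocks are uniformly random disjoint subsets of $G$.

Alice keeps a reference value $\mu$, initially $V(s)$. She accepts a block if this leaves $V(s,\sigma)\geq\mu/2$. Otherwise she claims it, leaves $\sigma$ unchanged, and starts a new *phase* with $\mu:=V(s,\sigma)$. Each claim reduces $\mu$ by a factor of at most $2$. As long as she has made at most $d_t$ claims in this round, we thus have
$$\mu\geq2^{-d_t}e^{-d_{t-1}}\geq4e^{-d_t}\qquad\text{and}\qquad V(s,\sigma)\geq2e^{-d_t}. \tag{5}$$

Consider the start of one of the first $d_t+1$ phases, and condition on the blocks and messages inspected so far in this round. Let $R$ be the rest of $G$. Let $D$ be the union of the remaining open blocks, which we may assume to be non-empty, and let $f$ be $U(s,\cdot)$ with $\sigma$ substituted. Then $f$ has mean $\mu$, and $D$ is a uniformly random subset of $R$ of a fixed size, at most $mg$.

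Given the remaining blocks, the values that result from accepting them one by one form a martingale that ends in $f_D$. The phase ends with a claim only if this martingale falls below $\mu/2$. By Doob's maximal inequality, Lemma 2 and (2), this has probability at most
$$\frac{\mathbb E\,\varphi(f_D/\mu)}{\varphi(1/2)}\leq 64\,m\delta\,d_r\leq e^{-1}.$$
So Alice needs more than $d_t$ claims with probability at most $e^{-d_t}$.

If she does not, then by (5) each $U_\ell$ is at least $e^{-d_t}$ with probability at least $e^{-d_t}$. The probability that no legal $\ell$ achieves this is again at most $e^{-d_t}$. Taking a union bound with (4), and using Lemma 7, we find that
$$\Pr(F(z)\neq1)\leq\sum_{t=1}^r2e^{-4d_t/5}\leq\delta/4 .$$
By symmetry and monotonicity, $F$ computes the majority of any given input with error probability at most $\delta/4$.

We now pass from majority to parity in the standard way. Let $m':=(m+1)/2$. For $x\in\{0,1\}^{m'}$ and $1\leq\theta\leq m'$, let
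$$T_\theta(x):=F(x,1^{m'-\theta},0^{\theta-1}),$$
and let $T_{m'+1}:=0$. When $F$ is correct, $T_\theta$ tests whether $x$ has weight at least $\theta$. The formula $\bigvee_{\theta\text{ odd}}(T_\theta\wedge\neg T_{\theta+1})$, with $\theta\leq m'$, therefore computes the parity of any given $x$ with probability at least $3/4$.

It is correct on both ends of any given edge of the cube with probability at least $1/2$, so its expected average sensitivity is at least $m'/2\geq m/4$. By Lemma 5 and (4), its depth is at most $r+4$ and its size is at most $\lambda^3N^2\leq e^{d_{r+1}}$. Theorem 4 gives $m/4\leq(2C_0d_{r+1})^{r+3}$, and (3) follows. ∎

## 6. Protocols with Many Rounds

Proposition 8 loses a factor $\ln\lambda$ in every round. To reach logarithmically many rounds, we give Alice and Bob a single budget each for the entire game.

**Proposition 9.** *There is a constant $c>0$ such that $k\geq r(\lambda^{c/r}-1)$ whenever $\delta\leq c$.*

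*Proof.* Let $m$ be the largest odd number not exceeding $\lambda^{1/21}$. We take $\delta$ to be small throughout, and in particular assume that $m\geq200$. We first suppose that $k<m$ and $r<m$. Let
$$d:=\Big\lceil\frac{40(k+r)}{\ln m}\Big\rceil,\qquad L:=64\cdot32^r\,m^{2d}p^{-3},\qquad \eta:=\frac1{2m^2}.$$
Then $\ln L\leq90(k+r)+2\ln m\leq m^2$.

A sequence of moves is legal if $\sum_t|J_t|\leq d$ and $\prod_t\ell_t\leq L$. There are at most $(mr+1)^d\leq m^{2d}$ choices for the sets, and at most $L^2(\sum_\ell\ell^{-2})^r$ choices for the integers. Hence
$$N\leq2^rm^{2d}L^2. \tag{6}$$

*The strategy.* Alice accepts a block if this leaves $V(s,\sigma)$ at least $1-\eta$ times its current value, and claims it otherwise. She then lets $X_\ell:=U_\ell/V(s,\sigma)$ and chooses an $\ell$ that minimises $\ell/X_\ell$. This is a discrete version of a selection rule of Li and El Gamal [11]. The minimum is almost surely finite and attained, because the $X_\ell$ are bounded and have mean one.

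Let $\ell_t$ be her choice in round $t$, and let $W_t$ be the larger of this minimum and $1$. She *gives up* as soon as $\prod_tW_t$ exceeds $pL/2$, or as soon as she needs a claim beyond her first $d$.

Until she gives up, the situation $s$ after $t$ rounds satisfies
$$1\geq V(s)\geq p\,(1-\eta)^{mt}\prod_{\tau\leq t}\frac{\ell_\tau}{W_\tau}.$$
Since $(1-\eta)^{mr}\geq1/2$, her moves are legal, and her current value $V(s,\sigma)$ is always at least $1/L$. By Lemma 7, it follows that $F(z)=1$ unless some truthful sequence of Bob makes her give up. We bound the two reasons for giving up separately.

*The first reason.* Fix a truthful sequence of Bob. In each round, conditionally on the past, the $X_\ell$ are independent and identically distributed with mean one. For all $x\geq1$, therefore,
$$\Pr(W_t>x)=\prod_{\ell\geq1}\Pr(xX_1<\ell)\leq\exp\big(-\mathbb E\lfloor xX_1\rfloor\big)\leq e^{1-x}.$$
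So the conditional expectation of $W_t^3$ is at most $16$. Setting all later $W_t$ equal to $1$ once she has given up, we obtain $\mathbb E\prod_tW_t^3\leq16^r$. By Markov's inequality and (6), the probability that some sequence of Bob makes her give up for the first reason is at most
$$N\cdot16^r\Big(\frac2{pL}\Big)^3\leq\frac18 .$$

*The second reason.* In this case, Alice reaches a truthful position $u$ of length less than $r$, and there selects a set $J$ of open blocks that brings her total number of claims to exactly $d+1$. There are at most $rN^2m^{d+1}$ candidates for the pair $(u,J)$. Fix one of them.

Extend $u$ by the moves $(J,1)$ and $(\emptyset,1)$, and let $\bar s$ be the resulting situation. This extension is not legal, but the definition of $\bar s$ and the proof of Lemma 6 apply to it unchanged. For each of the $d+1$ blocks $j$ that Alice claims, consider the round in which she claims it. Let

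- $s_j$ be the part of $\bar s$ before that round;
- $\sigma_j$ be the messages of $\bar s$, in that round, of those blocks $j'<j$ that are still open at the end of the round;
- $\xi_j$ be the default messages of $D_j$ in that round.

If her strategy produces the pair $(u,J)$, then each of the $d+1$ events
$$E_j:=\big\{V(s_j,\sigma_j)\geq1/L\ \text{ and }\ V(s_j,\sigma_j\cup\xi_j)<(1-\eta)V(s_j,\sigma_j)\big\}$$
occurs. The messages $\xi_j$ have been overruled, so they do not appear in $\bar s$.

Condition on $G$ and $\bar s$. Reveal the blocks $D_j$ with $z_j=1$ in increasing order of $j$, together with $\xi_j$ where it is defined. Then $\sigma_j$ is known before step $j$, and $E_j$ is decided at step $j$. By Lemma 6, given the earlier steps, $D_j$ is a uniformly random subset of size $g$ of the rest of $G$, and $\xi_j$ is a fresh sample of its messages in situation $s_j$. By Markov's inequality, Lemma 2 and (2), the conditional probability of $E_j$ is at most
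$$\frac{2}{\eta^2}\cdot8\delta\ln L\leq64\,m^6\delta\leq m^{-14}.$$
All $d+1$ events therefore occur with probability at most $m^{-14(d+1)}$.

By (6), we have $N^2\leq2^{24+22r}e^{12k}m^{12d}$. The probability that some sequence of Bob makes her give up for the second reason is thus at most
$$rN^2m^{-13(d+1)}\leq2^{24+23r}e^{12k}m^{-d}\leq2^{24+23r}e^{-40r}\leq\frac18 .$$

*Applying Theorem 4.* We have shown that $F$ agrees with the majority function, with probability at least $3/4$, on any given input of weight $(m\pm1)/2$. Majority has average sensitivity at least $\sqrt m/2$, and all its sensitive edges join two such inputs. So some realisation of $F$ has average sensitivity at least $\sqrt m/4\geq\lambda^{1/50}$.

By Lemma 5 and (6), the logarithm of its size is $O(k+r+\ln m)$. This is $O(k+r)$ by Proposition 3. Theorem 4, with $\kappa=r+1\leq2r$, now provides a constant $C_2\geq e$ such that
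$$1+k/r\geq\lambda^{1/(100r)}/C_2. \tag{7}$$

To conclude, we drop the assumption that $k,r<m$. Let $c\leq c_0:=1/(200\ln C_2)$ and distinguish three cases.

- If $r\geq c_0\ln\lambda$, then $r(\lambda^{c/r}-1)\leq2c\ln\lambda\leq k$, by Proposition 3.
- If $k\geq m$, then $r(\lambda^{c/r}-1)\leq\lambda^c\leq k$.
- Otherwise $k,r<m$, so (7) holds. Moreover $C_2\leq\lambda^{1/(200r)}$, and therefore $k\geq r(\lambda^{1/(200r)}-1)\geq r(\lambda^{c/r}-1)$. ∎

## 7. Matching Protocols

Following Feige [6], we first appoint two *delegates*, at least one of whom should be honest, and then let them select the leader. The next lemma uses his lightest-bin method and is proved in Appendix A.

**Lemma 10.** *Let $n\geq3$.*

1. *In three rounds, the players can appoint two delegates, not necessarily distinct, such that at least one is honest with probability at least $n^{-O(1)}$.*
2. *In $\log^*n+O(1)$ rounds, they can appoint a committee of $O(\delta^{-3})$ players that has an honest majority with probability at least $1/3$.*

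The selection can be carried out in two ways. The first is Feige's game on a formula for majority, played several levels at a time. The second is a version of the usual divide-and-conquer construction of small-depth threshold circuits; see for instance [10].

**Proposition 11.** *Suppose that at least one delegate is honest. For every $t\geq1$, there are $t$-round protocols that select an honest leader with probability at least $\exp(-2t\,n^{C_3/t})$ and at least $(n+1)^{-t\lceil n^{1/t}\rceil}$, respectively, where $C_3\geq1$ is a constant.*

*Proof.* Let $G$ be the set of $h$ honest players. By Valiant's theorem [18], strict majority on $n$ bits has a monotone formula of fan-in two and depth at most $C_3\log_2n$. The delegates walk from its root to a leaf, whose variable names the leader. The first delegate steers at OR gates, and the second at AND gates.

In each round they descend $a:=\lceil(C_3\log_2n)/t\rceil$ levels. To do so, each of them broadcasts a random direction for every one of her gates in those levels below the current gate. There are fewer than $2^a\leq2n^{C_3/t}$ such gates.

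The formula is true on the indicator of $G$ and false on the indicator of $G^c$. The first delegate has directions that keep the current gate true on the former input, whatever the second does. The second has directions that keep it false on the latter input. In both cases the walk ends at a player in $G$. An honest delegate broadcasts such directions in all rounds with probability at least $2^{-t2^a}$, which gives the first bound.

For the second bound, we maintain a set $S$ of candidates. Each delegate has an estimate in $\{0,\dots,|S|\}$ of $|S\cap G|$, and the two estimates add up to more than $|S|$. Initially $S$ contains all players and both estimates are $h$.

In each round, $S$ is split as evenly as possible into $b:=\lceil n^{1/t}\rceil$ parts. Each delegate broadcasts a uniformly random vector in $\{0,\dots,n\}^b$, which gives her estimates for the parts. A vector that is inconsistent with her previous estimate, or with the sizes of the parts, is replaced by a fixed consistent one. We continue with the first part whose two estimates add up to more than its size.

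After $t$ rounds, $S$ is a singleton and both estimates are $1$. With probability at least $(n+1)^{-bt}$, all estimates of an honest delegate are correct, and the remaining candidate is then honest. ∎

We can now state our main result.

**Theorem 12.** *There are constants $c,C>0$ with the following property. Consider either leader election or coin flipping, with $n\geq3$ players of whom a fraction $(1+\delta)/2$ is honest. Let $p_r$ be the supremum of the success probabilities of all $r$-round protocols.*

1. *For all $r$, we have $p_r\leq4\delta$.*
2. *For all $r$ and all $\delta\leq c$,*
$$\ln\frac1{p_r}\geq\max\bigg\{r\big(\delta^{-c/r}-1\big),\ \frac{\delta^{-1/(r+5)}}{\big(C\ln(1/\delta)\big)^{r+2}}\bigg\}.$$
3. *For all $r\geq5$,*
$$\ln\frac1{p_r}\leq C\min\Big\{r\big(n^{C/r}-1\big),\ r\,n^{1/(r-4)}\ln n\Big\}.$$
*With $\log^*n+C$ additional rounds, $n$ may be replaced by $C\delta^{-3}$ in this bound.*

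*Proof.* For coin flipping, parts 1 and 2 follow from Propositions 3, 8 and 9. An $r$-round election with success probability $p$ gives an $(r+1)$-round coin flip with success probability at least $p/2$. This proves part 1 for leader election. It also proves part 2, after adjusting the constants, because $\ln(1/p)\geq\frac12\ln(2/p)$ when $p\leq1/2$.

For part 3, spend three rounds on Lemma 10(1) and $t=r-4$ rounds on Proposition 11. For coin flipping, let the leader flip a coin in the last round. The second protocol of Proposition 11 gives the second bound.

The first protocol gives the first bound if $t\leq\log_2n$, since then $n^{C_3/t}\leq2(n^{C_3/t}-1)$, and $t\geq r/5$. For larger $t$, we use only $\lceil\log_2n\rceil$ of these rounds, which gives $\ln(1/p_r)=O(\ln n)$. This term, like the cost of appointing the delegates, is absorbed because $r(n^{C/r}-1)\geq C\ln n$. For the final statement, run these protocols within the committee of Lemma 10(2). ∎

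## 8. Consequences of Theorem 12

Part 1 of Theorem 12 shows that a polynomial in $\delta$ is the best success probability one can ask for. Parts 2 and 3 tell us how many rounds it takes to get there.

**Corollary 13.** *Fix a sufficiently large constant $a$, and let $\delta\leq c$. For both tasks, a success probability of $\delta^a$ requires $\Omega(\log(1/\delta))$ rounds, and can be achieved in $\log^*n+O(\log(1/\delta))$ rounds. In particular, if $(n+1)/2$ players are honest, a success probability of $n^{-a}$ takes $\Theta(\log n)$ rounds.*

*Proof.* Suppose that $p_r\geq\delta^a$. Since $e^x-1\geq x^2/2$ for $x\geq0$, part 2 gives $a\ln\lambda\geq(c\ln\lambda)^2/(2r)$. Hence $r\geq c^2\ln\lambda/(2a)$. For the upper bound, apply the final statement of part 3 with $r=5+\lceil\ln\lambda\rceil$. ∎

For a majority of a single player we have $\delta=1/n$, and parts 2 and 3 also match when the number of rounds is small. For every fixed $r\geq5$, they give
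$$n^{1/(r+5)-o(1)}\leq\ln(1/p_r)\leq n^{1/(r-4)+o(1)}.$$
So the exponent is determined up to a shift of nine rounds. The lower bounds hold for messages of any length, and against cheaters who are chosen before the protocol starts.

## 9. Conclusion

We have shown that an $r$-round protocol for a slim honest majority gives rise to a random formula for the majority function, of depth $r+2$, whose size is controlled by the success probability. Feige's construction goes in the opposite direction, from formulas to protocols. Together they determine the number of rounds needed for a success probability polynomial in $\delta$, up to a constant factor, whenever $\log(1/\delta)\geq\log^*n$.

Our formula has fewer than $1/\delta$ variables, so it gives no information on whether the term $\log^*n$ is necessary for fixed $\delta$. Nor have we determined the optimal success probability with unlimited rounds. It lies between Feige's $\Omega(\delta^{1.65})$ and our $4\delta$.

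## Appendix A. Proof of Lemma 10

For real $K\geq3$ and $\gamma\geq1/3$, call a publicly known set of players a *$(K,\gamma)$-committee* if it has at most $K$ members, of whom at least $\gamma K$ are honest.

Given $0<\varepsilon<1$, let each member choose one of $b:=\lceil K\varepsilon^2/(24\ln K)\rceil$ bins uniformly at random, and keep a bin with the fewest members. We claim that, with probability at least $1-1/K$, the result is a $(K',(1-\varepsilon)\gamma)$-committee, where
$$3\leq K':=K/b\leq24\,\varepsilon^{-2}\ln K .$$
This is trivial if $b=1$. Otherwise $K'\geq12\varepsilon^{-2}\ln K$. By the Chernoff bound, any given bin then receives fewer than $(1-\varepsilon)\gamma K'$ honest members with probability at most $\exp(-\varepsilon^2\gamma K'/2)\leq K^{-2}$. There are at most $K$ bins, and the lightest has at most $K'$ members, so the claim follows.

For part 1, start from the $(n,1/2)$-committee of all players and apply this step twice with $\varepsilon=1/10$. With probability at least $4/9$, this yields a $(K,0.405)$-committee with $K=O(1+\ln\ln n)$.

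In the third round, each member votes for a uniformly random member. At most two members receive more than $K/3$ votes. They become the delegates, and any vacancy is filled by a fixed rule. With probability at least $K^{-K}\geq n^{-O(1)}$, all honest members vote for the same honest member, who is then a delegate.

For part 2, start from $K=n$ and $\gamma=(1+\delta)/2$, and fix a large constant $C_4$. As long as $\ln K\geq C_4/\delta$, apply the step with $\varepsilon=\delta/\ln K$. Then $K'\leq(\ln K)^5$, so this takes at most $\log^*n+O(1)$ rounds. In each of them $\ln K$ at least halves. The values of $\varepsilon$ therefore add up to at most $\delta/4$, and the failure probabilities to at most $1/4$.

Finish with one step with $\varepsilon=\delta/4$, which fails with probability at most $1/3$. With probability at least $1/3$, the result is a $(K,\gamma)$-committee with
$$K\leq384\,C_4\,\delta^{-3}\qquad\text{and}\qquad\gamma\geq\tfrac12(1+\delta)(1-\delta/4)^2>\tfrac12 .$$
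Such a committee has an honest majority. ∎
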